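\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\E{\mathbb{E}}
\def\G{\mathsf G}
\def\Vs{\mathsf V}
\def\Ss{\mathsf S}
\def\es{\mathsf e}
\def\vs{\mathsf v}
\def\Ps{\mathsf P}
\def\Qs{\mathsf Q}
\def\Kc{\mathcal K}
\def\Ec{\mathcal E}
\def\Pc{\mathcal P}
\def\B{\operatorname{B}}
\def\OPT{\operatorname{OPT}}
\def\SOS{\operatorname{SOS}}
\def\one{\mathbf 1}
\def\bo{\mathbf o}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\bc{\mathbf c}
\def\bd{\mathbf d}
\def\ER{Erd\H{o}s-R\'enyi\ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Sum-of-squares lower bounds for matching random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
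\maketitle

\begin{abstract}
For two independent \ER graphs $\mathbf G(n,q)$, we ask whether the sum-of-squares hierarchy can certify that no vertex matching makes them look correlated. For all $1/n\le q\le 1/2$ and $2\le D\le\sqrt n$, we prove that level $D$ of the hierarchy cannot rule out an edge correlation of $D^{-4}(\log n)^{-15}$. A polynomially large level is therefore needed at every polynomially small correlation. This includes the recovery threshold of Ding and Du for graphs with polynomial average degree. It also follows that the maximum quadratic assignment problem has integrality gap $n^{1/2-o(1)}$ at every level $n^{o(1)}$, where the exponent $1/2$ is optimal. The proof replaces the usual graph-matrix analysis of pseudo-calibration by an exact operator factorization and the branching rule for the symmetric group.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the computational difficulty of matching two correlated \ER graphs. Let $V$ and $\Vs$ be sets of $n$ vertices. Let $E_0$ and $\mathsf E_0$ be their sets of unordered pairs, let $N=\binom n2$, and let $\B$ be the set of bijections from $V$ to $\Vs$. For $q\in(0,1/2]$ and $\rho\in[0,1)$, the law $\Qs_\rho$ of a triple $(\pi^*,G,\G)$ is defined as follows. The matching $\pi^*$ is uniform on $\B$. Given $\pi^*$, the pairs of edge indicators $(G_e,\G_{\pi^*(e)})$, $e\in E_0$, are independent, and each consists of two Bernoulli variables with mean $q$ and correlation $\rho$. Sub-sampling $\mathbf G(n,p)$ twice with probability $s$, as in \cite{DD23b}, corresponds to $q=ps$ and $\rho=\frac{s(1-p)}{1-ps}$. We write $\Ps$ for the law of two independent $\mathbf G(n,q)$ graphs, and put $\sigma^2=q(1-q)$.

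For $\pi\in\B$, let $\Ec_\pi=\{e\in E_0:G_e=\G_{\pi(e)}=1\}$ be the edge set of the $\pi$-intersection graph, and let $\OPT=\max_\pi|\Ec_\pi|$. Under $\Qs_\rho$ the mean of $|\Ec_{\pi^*}|$ is $Nq^2+\rho\sigma^2N$. Under $\Ps$, Bernstein's inequality and a union bound over $\B$ give, with high probability,
\begin{equation}\label{eq:opt}
\OPT\le Nq^2+O\big(qn^{3/2}\sqrt{\log n}+n\log n\big)\,.
\end{equation}
So exhaustive search rules out every correlation $\rho\gg(n^{-1/2}+(nq)^{-1})\log n$. We ask how much of this can be done by convex relaxation.

Let $\Pc_D$ be the span of the functions on $\B$ that depend only on the images of at most $D$ vertices. These are the polynomials of degree at most $D$ in the entries $\one\{\pi(v)=\vs\}$ of the permutation matrix. Write $\E_\pi$ for the uniform average over $\B$. A \emph{level-$D$ pseudo-density} is a function $\mu:\B\to\mathbb R$ with
\[
\E_\pi[\mu]=1\quad\text{and}\quad\E_\pi[\mu f^2]\ge0\ \text{ for all }f\in\Pc_D\,.
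\]
Its \emph{value} is $\E_\pi[\mu\,|\Ec_\pi|]$. For $D\ge2$, let $\SOS_D$ be the largest value of a level-$D$ pseudo-density. This is the optimum of a semidefinite program of size $n^{O(D)}$, the degree-$2D$ sum-of-squares relaxation \cite{Las01,Par00} of $\OPT$. Every polynomial identity satisfied by permutation matrices is built into the definition. Our main result is the first item below.

\begin{thm}\label{thm:main}
Suppose $1/n\le q\le1/2$ and $2\le D\le\sqrt n$. For $(G,\G)\sim\Ps$, the following hold with probability $1-o(1)$.
\begin{itemize}
\item If $0\le\rho\le D^{-4}(\log n)^{-15}$, then there is a level-$D$ pseudo-density $\mu$ such that for all $f\in\Pc_D$,
\begin{equation}\label{eq:main-1}
\Big|\E_\pi\big[\mu f^2\,\big(|\Ec_\pi|-Nq^2-\rho\sigma^2N\big)\big]\Big|\le n\sqrt{qD}\,(\log n)^2\;\E_\pi[\mu f^2]\,.
\end{equation}
In particular, $\SOS_D\ge Nq^2+\rho\sigma^2N-n\sqrt{qD}(\log n)^2$.
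\item Conversely, for an absolute constant $C$,
\begin{equation}\label{eq:main-2}
\SOS_D\le Nq^2+Cn^2\sqrt{(\log n)/D}\,.
\end{equation}
\end{itemize}
\end{thm}

Because of the multipliers $f^2$, the lower bound also applies when ``$|\Ec_\pi|$ is large'' is imposed as a constraint. For fixed $q$ and $\varepsilon\in(0,1/2)$, the level needed to rule out correlation $n^{-\varepsilon}$ lies between $n^{\varepsilon/4-o(1)}$ and $n^{2\varepsilon+o(1)}$.

The theorem also shows that the relaxation is far from tight on correlated graphs, and that it has nearly optimal solutions carrying no information on $\pi^*$.

\begin{corollary}\label{cor:planted}
Let $(\pi^*,G,\G)\sim\Qs_\rho$ and $\rho_*=\max\{\rho,n^{-1/2},(nq)^{-1}\}$. If $2\le D\le\rho_*^{-1/4}(\log n)^{-5}$, then with high probability
\[
\SOS_D\ge\OPT+\rho_*qN(\log n)^2\,.
\]
Moreover, on an extension of the probability space there is a random level-$D$ pseudo-density which is independent of $\pi^*$ and whose value is, with high probability, at least $\SOS_D-2\rho_*qN\log n$.
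\end{corollary}

For $p=n^{-\alpha+o(1)}$, Ding and Du \cite{DD23b} proved that partial recovery becomes possible when $nps^2$ crosses a constant $\lambda_*(\alpha)$. If $0<\alpha<1$ and $nps^2$ is constant, Corollary~\ref{cor:planted} applies up to level $n^{(1-\alpha)/8-o(1)}$. It applies at a level $n^{\Omega(1)}$ for all $s$ from this threshold up to $n^{-\varepsilon}$, for any fixed $\varepsilon>0$. At constant $s$ the matching can be found in polynomial time \cite{DL23}.

Our last statement concerns the maximum quadratic assignment problem, of which $\OPT$ is the unweighted case. Makarychev, Manokaran and Sviridenko \cite{MMS14} approximate it within a factor $O(\sqrt n)$ by rounding a linear program whose constraints hold at level $2$. No level $n^{o(1)}$ improves this exponent.

\begin{corollary}\label{cor:qap}
Let $q=n^{-1/2}$ and $2\le D\le n^{1/8}$. With high probability under $\Ps$,
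\[
\SOS_D\ge\frac{\sqrt n}{D^4(\log n)^{17}}\cdot\OPT\,.
\]
\end{corollary}

These results are unconditional, but they have limits. They do not treat correlations above $(\log n)^{-15}$, so they say nothing about the conjectured constant threshold for very sparse graphs. We do not expect the exponent $4$ to be sharp. Like other integrality gaps, they do not exclude an algorithm that uses the exact optimizer of the relaxation in some indirect way.

\subsection{Background and related results}

The information-theoretic thresholds for detection and recovery were found by Wu, Xu and Yu \cite{WXY22,WXY23} and by Ding and Du \cite{DD23a,DD23b}. See \cite{Du25} for the recoverable fraction and \cite{Vas26} for inhomogeneous graphs. The estimators in these papers search over all matchings, and \cite{DD23b} points to the computational transition as the harder open problem.

Known efficient algorithms need much larger correlation. Methods based on trees work when $\rho^2$ exceeds Otter's constant, approximately $0.338$, and the average degree is large enough \cite{MWXY23,GMS24,CWY26}. When $nq\ge n^{\Omega(1)}$, any constant correlation suffices \cite{DL23}; see \cite{BCLSS19} for earlier quasi-polynomial algorithms. Specific convex relaxations have been analyzed for $\rho$ close to $1$ \cite{FMWX23,MVVW26}.

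The main evidence for hardness is due to Ding, Du and Li \cite{DDL23}. They showed that polynomials of degree $O(1/\rho)$ do not strongly separate $\Qs_\rho$ from $\Ps$, and proved a low-degree bound below Otter's threshold when $nq=n^{o(1)}$. Li \cite{Li25} deduced hardness of partial recovery from a version of the low-degree conjecture. Low-degree bounds are not known to imply sum-of-squares lower bounds; see \cite{HKPRSS17} for conjectures in this direction. Sum-of-squares gaps for graph isomorphism are known on graphs that encode parity constraints \cite{OWWZ14}. We know of no earlier sum-of-squares lower bound for matching \ER graphs.

\subsection{Connection to previous works}

Our pseudo-density is the truncated likelihood ratio prescribed by the pseudo-calibration method of Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHKKMP19}. The plan of writing the moment matrix as $LQL^*$ with a well-conditioned $Q$ is also theirs. In \cite{BHKKMP19} and its successors, such as \cite{PR20,JPRTX21,JPRX23}, the factors are built from minimum vertex separators, and a long combinatorial analysis controls the intersection terms. In our setting there is the further difficulty that the hidden object is a permutation, so its coordinates are dependent.

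What is new here is the way $Q$ is bounded. We define $L$ and $Q$ by exact block Gaussian elimination over formal power series, and never compute them. The moment matrices of all instances together form a single operator, which has an explicit product formula. That formula mixes different instances, but it can be rearranged into triangular form with good norm bounds. Since triangular factorizations are unique, the resulting middle factor must be $Q$. The trace method then turns the operator bound into a bound for a typical instance.

Several ingredients are borrowed. Our weights, which charge for both vertices and edges, are analogous to the sparse separator weights of \cite{JPRTX21,JPRX23}. The product formula is a discrete form of Wick ordering, and related decompositions underlie norm bounds for matrix chaoses \cite{HP93,BLNH25}. The description of $\Pc_D$ by Young diagrams is from \cite{EFP11}. Triangular truncation and factorization near the identity are classical \cite{KP70,GK70}. Finally, \eqref{eq:main-2} is a routine application of correlation rounding \cite{BRS11,RT12}, in the spirit of \cite{AFK02}.

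\subsection{Notations}

The letter $C$ denotes an absolute constant that may change from line to line. Logarithms are natural and $n$ is large.

$\bullet$ \emph{Characters.} We put $\chi(x)=(x-q)/\sigma$ and $\chi_S(G)=\prod_{e\in S}\chi(G_e)$. Since $q\le1/2$, we have $q\le\sigma$ and $q\le2\sigma^2$.

$\bullet$ \emph{Sets.} For $F\subset E_0$, $V(F)$ is the set of endpoints of edges in $F$. We write $U+v$ for $U\cup\{v\}$ and $F-e$ for $F\setminus\{e\}$.

$\bullet$ \emph{Series.} A series is a formal power series $Z=\sum_{r\ge0}t^rZ_r$ whose coefficients are operators on a finite-dimensional real Hilbert space. Adjoints are taken coefficientwise. For $\theta>0$ we put $\|Z\|_\theta=\sum_r\theta^r\|Z_r\|$. This norm is submultiplicative.

$\bullet$ \emph{Triangular operators.} Suppose the space is an ordered orthogonal sum of blocks. An operator is \emph{lower triangular} if it maps each block into the sum of that block and the later ones. Upper and strictly triangular operators are defined accordingly.

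\section{Possibility for certification}\label{sec:possibility}

In this section we prove Theorem~\ref{thm:main}-\eqref{eq:main-2}. After conditioning on the images of a few vertices, a pseudo-density looks pairwise independent, and its value can be compared with that of true matchings.

Let $\mu$ be a level-$D$ pseudo-density. An indicator is its own square, so $\mu$ defines consistent probability laws for $\pi|_U$, $|U|\le D$. For $0\le k\le D-1$, let $h_k$ be the entropy of $\pi(v)$ given $\pi(v_1),\dots,\pi(v_k)$, averaged over independent uniform vertices $v,v_1,\dots,v_k$. Since $0\le h_k\le\log n$, some $k\le D-2$ has $h_k-h_{k+1}\le\frac{\log n}{D-1}$. We may therefore fix $v_1,\dots,v_k$ so that the conditional mutual information of $\pi(v)$ and $\pi(v')$, averaged over $v$ and $v'$, is at most $\frac{\log n}{D-1}$.

Let $x_{v\vs}$ be the conditional probability that $\pi(v)=\vs$ given $\pi(v_1),\dots,\pi(v_k)$. The random matrix $x$ is doubly stochastic. By the inequalities of Pinsker and Jensen, and then by Birkhoff's theorem,
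\begin{align*}
2\,\E_\pi[\mu\,|\Ec_\pi|]&\le\E\sum_{v,v',\vs,\vs'}G_{vv'}\G_{\vs\vs'}x_{v\vs}x_{v'\vs'}+Cn^2\sqrt{(\log n)/D}\\
&\le\max_{\pi,\pi'\in\B}\sum_{v,v'}G_{vv'}\G_{\pi(v)\pi'(v')}+Cn^2\sqrt{(\log n)/D}\,.
\end{align*}
For fixed $\pi,\pi'$, the last sum has mean at most $2Nq^2$ under $\Ps$, and each of the $2N$ edge indicators changes it by at most $2$. McDiarmid's inequality and a union bound show that the maximum is at most $2Nq^2+Cn^{3/2}\sqrt{\log n}$ with high probability. This proves \eqref{eq:main-2}.

\section{Impossibility for certification}\label{sec:impossibility}

In this section we prove Theorem~\ref{thm:main}-\eqref{eq:main-1}. We fix
\begin{equation}\label{eq:parameters}
R=2\lceil D\log n\rceil\,,\quad T=\lceil15R\log n\rceil\,,\quad\theta=\frac{c_0}{T^{3/2}(\log n)^3}\,,\quad\Lambda=C_0\,\sigma\sqrt{NT}\,,
\end{equation}
where $c_0$ is a small and $C_0$ a large absolute constant. Note that $T=O(D\log^2n)=o(n)$.

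With $t=\sqrt\rho$, the likelihood ratio of $\Qs_\rho[\,\cdot\mid\pi^*=\pi]$ with respect to $\Ps$ is
\begin{equation}\label{eq:likelihood}
\prod_{e\in E_0}\big(1+t^2\chi(G_e)\chi(\G_{\pi(e)})\big)\,.
\end{equation}
Let $\mu_0(\pi)$ be its Taylor polynomial of degree $R$ in $t$. We will show that $\mu=\mu_0/\E_\pi[\mu_0]$ has the required properties.

There are two obstacles. First, the quadratic form $f\mapsto\E_\pi[\mu_0f^2]$ has eigenvalues of very different sizes, and only its Schur complements can be expected to be close to the identity. Second, when $q$ is small, a common edge contributes a large factor of about $\rho/q$ to \eqref{eq:likelihood}. We handle the second obstacle by enlarging the form, so that common edges may be marked. Section~\ref{subsec:marked} sets this up and reduces the theorem to Proposition~\ref{prop:typical}, which is proved in the remaining subsections. Three algebraic lemmas are proved in the appendix. Unless stated otherwise, $t$ is a formal variable.

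\subsection{Marked edges and blocks}\label{subsec:marked}

Let $\Kc$ be the space of real functions $u(G,\G,\pi,F)$, defined for $F\subset\Ec_\pi$, with norm
\[
\|u\|^2=\E_{(G,\G)\sim\Ps}\,\E_\pi\sum_{F\subset\Ec_\pi}u(G,\G,\pi,F)^2\,.
\]
The edges of $F$ are called \emph{marked}. The \emph{fiber} over $(G,\G)$ is the space of functions of $(\pi,F)$ alone, with squared norm $\E_\pi\sum_Fu^2$. An operator on $\Kc$ is \emph{fiberwise} if it acts on each fiber separately.

Fix $\pi$. Each $e\in E_0$, which we call a \emph{site}, is in one of five states. It is either unmarked, with $(G_e,\G_{\pi(e)})\in\{00,01,10,11\}$, or marked, which we denote by $*$. Let $\mathfrak h$ be the $L^2$ space on these five states, with respective masses $(1-q)^2,\sigma^2,\sigma^2,q^2,q^2$. Then $\Kc$ is the orthogonal sum over $\pi$ of copies of $\mathfrak h^{\otimes E_0}$. For an operator $z$ on $\mathfrak h$, the \emph{single-site operator} $z_e$ applies $z$ at the site $e$ in every copy.

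Define a self-adjoint series $m$ on $\mathfrak h$ by
\begin{equation}\label{eq:m}
\begin{aligned}
(mg)(xy)&=\big(1+t^2\chi(x)\chi(y)\big)g(xy)+t\chi(1)\one\{x=y=1\}\,g(*)\,,\\
(mg)(*)&=g(*)+t\chi(1)\,g(11)\,,
\end{aligned}
\end{equation}
and put
\[
M=\prod_{e\in E_0}m_e\,,\qquad M'=M\cdot\big(|\Ec_\pi|-Nq^2-t^2\sigma^2N\big)\,.
\]
The only states that $m$ mixes are $11$ and $*$, so $M$ and $M'$ are fiberwise. We regard a function $f$ on $\B$ as an element of each fiber, supported on $F=\emptyset$. Then $\langle f,Mf\rangle$ is the average over $\pi$ of $f^2$ times \eqref{eq:likelihood}. Hence, in each fiber,
\begin{equation}\label{eq:mu-M}
\E_\pi[\mu_0f^2]=\sum_{r\le R}t^r\langle f,M_rf\rangle\,.
\end{equation}

We next split $\Kc$ into blocks. For $U\subset V$, the permutations $\tau$ of $V\setminus U$ act on $L^2(\B)$ by $(\tau g)(\pi)=g(\pi\circ\tau)$. The irreducible representations of this group are indexed by Young diagrams with $n-|U|$ boxes. Let $P_{U,j}$ be the orthogonal projection onto the sum of the isotypic components whose diagram has first row of length $n-j$. Then $\sum_jP_{U,j}=I$, and $P_{U,j}=0$ for $j<|U|$. Also, $P_{U,j}$ commutes with multiplication by any function of $\pi|_U$. The next lemma is the only place where we use representation theory.

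\begin{lemma}\label{lem:levels}
Let $U\subset V$ and $j\le n/4$.

\noindent(a) For any $J$, the image of $\sum_{j'\le J}P_{U,j'}$ is spanned by the functions that depend only on $\pi|_{U'}$ for some $U'\supset U$ with $|U'|\le J$.

\noindent(b) If $g=P_{U,j}g$, then $g=P_{U+v,j}g+P_{U+v,j+1}g$ for every $v\in V$, and
\[
\sum_{v\in V}\|P_{U+v,j}g\|^2\le2j\|g\|^2\,,\qquad\sum_{v\in V}\|P_{U+v,j+1}g\|^2\le n\|g\|^2\,.
\]

\noindent(c) Suppose $v\notin U$, $g=P_{U+v,j}g$, and $g$ is supported on $\{\pi(v)=\vs\}$ for some $\vs$. Then $g=P_{U,j}g+P_{U,j-1}g$ and $\|P_{U,j-1}g\|^2\le\frac2n\|g\|^2$.
\end{lemma}

Let $\Pi_{i,j}$ be the projection on $\Kc$ that keeps the sets $F$ with $|F|=i$ and applies $P_{V(F),j}$ in the variable $\pi$. It is well defined and fiberwise, because the condition $F\subset\Ec_\pi$ involves $\pi$ only through $\pi|_{V(F)}$. The images of the $\Pi_{i,j}$ are our \emph{blocks}, and there are at most $n^3$ of them. Put
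\[
\omega_{i,j}=\sigma^in^{j/2}\,,\qquad\Omega=\sum_{i,j}\omega_{i,j}\Pi_{i,j}\,,\qquad\Pi_{\le k}=\sum_{i\le k,\ j\le2k}\Pi_{i,j}\,.
\]
We order the blocks by increasing weight $\omega_{i,j}$, breaking ties arbitrarily.

\begin{lemma}\label{lem:factor}
Consider an ordered orthogonal sum of at most $2^\ell$ blocks, where $\ell\ge1$ is an integer. Every series $Z$ with $Z_0=I$ has a unique factorization
\[
Z=(I+X)(I+\Delta)(I+Y)\,,
\]
where $X,\Delta,Y$ have no constant term and are strictly lower triangular, block diagonal and strictly upper triangular, respectively. Their coefficients of $t^r$ are fixed linear combinations of products of block projections and of coefficients of $Z$ whose indices sum to $r$. If $Z=Z^*$, then $Y=X^*$. If $\|Z-I\|_\theta\le\varepsilon\le1/(16\ell^2)$, then $\|X\|_\theta,\|\Delta\|_\theta,\|Y\|_\theta\le2\ell\varepsilon$.
\end{lemma}

Applying the lemma to $M$, we define series $L=I+X$, $Q=I+\Delta$ and $Q'$ by
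\begin{equation}\label{eq:LQL}
M=LQL^*\,,\qquad M'=LQ'L^*\,.
\end{equation}
All three are fiberwise, since $M$, $M'$ and the block projections are. Let
\[
\mathcal Z_r=\big\{Q_r\,,\ \Omega L_r^*\Omega^{-1}\,,\ \Lambda^{-1}Q_r'\big\}\,.
\]

\begin{proposition}\label{prop:typical}
With probability $1-o(1)$ under $\Ps$, in the fiber over $(G,\G)$ we have
\[
\|Z\,\Pi_{\le2R}\|\le3^{r+1}\theta^{-r}\quad\text{for all }0\le r\le R\text{ and }Z\in\mathcal Z_r\,.
\]
In addition, $L_r^*$ maps the image of $\Pi_{\le k}$ into that of $\Pi_{\le k+r}$, for all $k$ and $r$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}-\eqref{eq:main-1} assuming Proposition~\ref{prop:typical}]
We first show that blocks of very small weight are absent from a typical fiber. The expected number of edge sets $F$ of $G$ with $|F|=i$ and $|V(F)|=k$ is at most
\[
n^k\binom{2i^2}{i}q^i\le(12i)^in^k\sigma^{2i}\,,
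\]
since $k\le2i$. So the probability that some such $F$ has $1\le i\le2R$ and $n^k\sigma^{2i}<T^{-i}$ is at most $\sum_{i\ge1}2i(24R/T)^i=o(1)$. Recall that $P_{V(F),j}=0$ for $j<|V(F)|$. Thus, with high probability,
\begin{equation}\label{eq:sparse}
\omega_{i,j}\ge T^{-i/2}\quad\text{whenever $i\le2R$ and $\Pi_{i,j}$ is nonzero on the fiber.}
\end{equation}

From now on we work in one fiber where \eqref{eq:sparse} and the bounds of Proposition~\ref{prop:typical} hold. We set $t=\sqrt\rho$. By \eqref{eq:parameters} and the assumption on $\rho$,
\[
\eta:=3t\sqrt T/\theta=O\big(tD^2\log^7n\big)=o(1)\,.
\]
Let $f\in\Pc_D$ with $\|f\|=1$. All estimates below are uniform in $f$. By Lemma~\ref{lem:levels}(a), $f$ lies in the blocks $(0,j)$ with $j\le D$, so $1\le\|\Omega f\|\le n^{D/2}$. Put $y_r=t^rL_r^*f$ and $y=\sum_{r\le R}y_r$. Proposition~\ref{prop:typical} gives, for $r\le R$,
\begin{equation}\label{eq:Omega-y}
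\|\Omega y_r\|\le3\eta^rT^{-r/2}\|\Omega f\|\,.
\end{equation}
The vector $y_r$ lies in the image of $\Pi_{\le D+r}$, and $D+r\le2R$. So \eqref{eq:sparse} and $T\le n$ yield
\begin{equation}\label{eq:y-upper}
\|y_r\|\le T^{(D+r)/2}\|\Omega y_r\|\le3\eta^rn^D\,.
\end{equation}
Since $y_0=f$, \eqref{eq:Omega-y} also gives $\|\Omega y\|\ge1/2$. As $L^*$ is upper triangular, $y$ lies in blocks of weight at most $n^{D/2}$. Therefore
\begin{equation}\label{eq:y-lower}
\|y\|^2\ge n^{-D}/4\,.
\end{equation}

By \eqref{eq:LQL},
\begin{equation}\label{eq:expand}
t^r\langle f,M_rf\rangle=\sum_{a+b+c=r}\langle y_a,t^bQ_by_c\rangle\,.
\end{equation}
For $a,b,c\le R$, the summand has absolute value at most $27\eta^{a+b+c}n^{2D}$, by \eqref{eq:y-upper} and Proposition~\ref{prop:typical}. Since $\eta\to0$ and $R\ge2D\log n$, the quantity $\eta^{R-1}$ is eventually smaller than $n^{-AD}$ for every fixed $A$. Hence the triples with $a,b,c\le R<a+b+c$ contribute $O(n^{-2D})$ in total. From \eqref{eq:mu-M}, $Q_0=I$ and \eqref{eq:y-lower} we obtain
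\begin{equation}\label{eq:positive}
\E_\pi[\mu_0f^2]=\sum_{b\le R}\langle y,t^bQ_by\rangle+O(n^{-2D})=(1+o(1))\|y\|^2>0\,.
\end{equation}
Taking $f=1$ shows $\E_\pi[\mu_0]>0$, so $\mu$ is a level-$D$ pseudo-density.

Next, the definition of $M'$ gives
\[
\E_\pi\big[\mu_0f^2(|\Ec_\pi|-Nq^2-\rho\sigma^2N)\big]=\sum_{r\le R}t^r\langle f,M'_rf\rangle-\rho\sigma^2N\sum_{r=R-1}^Rt^r\langle f,M_rf\rangle\,.
\]
The last term is $O(n^{-2D})$ by \eqref{eq:expand}. We expand the first sum as before, with $Q'$ in place of $Q$. It equals $\sum_{b\le R}\langle y,t^bQ_b'y\rangle+O(n^{-2D})$. So the whole expression has absolute value at most $(3+o(1))\Lambda\|y\|^2$. Together with \eqref{eq:positive} and $\Lambda=O(n\sqrt{qD}\log n)$, this proves \eqref{eq:main-1}.
\end{proof}

\subsection{A product formula for the moment operator}\label{subsec:product}

We now factor $M$ in a second way, which is explicit but not fiberwise. The space $\mathfrak h$ has the orthonormal basis
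\[
\bo=1\,,\quad\ba=\chi(x)\,,\quad\bb=\chi(y)\,,\quad\bc=q^{-1}\one_{\{*\}}\,,\quad\bd=\chi(x)\chi(y)\,,
\]
where $\bo,\ba,\bb,\bd$ are taken to vanish at $*$. Let $\mathsf k$ map $\bo$ to $\sigma\bc$, let $\mathsf w$ map $\bc$ to $\sigma^{-1}\bd$, and let each vanish on the other four basis vectors. Let $\iota$ be multiplication by the indicator of $\{11,*\}$.

\begin{lemma}\label{lem:site}
Put $\mathsf x=(I+t\mathsf w)(I+t\mathsf k)$. Then
\[
m=\mathsf x\gamma\mathsf x^*\quad\text{and}\quad m\,(\iota-q^2-t^2\sigma^2)=\mathsf x\gamma'\mathsf x^*\,,
\]
where $\gamma$ and $\gamma'$ are self-adjoint polynomials in $t$, of degree at most $4$, whose coefficients have norm at most $C$. Moreover $\gamma_0=I$, $\gamma\bo=\bo$, $\langle\bo,\gamma'\bo\rangle=0$, and the coefficients of $\gamma'\bo$ have norm at most $C\sigma$.
\end{lemma}

Define
\[
K=\sum_e\mathsf k_e\,,\qquad W=\sum_e\mathsf w_e\,,\qquad\Gamma=\prod_e\gamma_e\,,\qquad\Gamma'=\sum_e\gamma'_e\prod_{e'\ne e}\gamma_{e'}\,.
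\]
Operators at different sites commute, $\mathsf k^2=\mathsf w^2=0$, and $\sum_e\iota_e$ is multiplication by $|\Ec_\pi|$. So Lemma~\ref{lem:site} gives
\begin{equation}\label{eq:product}
M=e^{tW}e^{tK}\,\Gamma\,e^{tK^*}e^{tW^*}\,,\qquad M'=e^{tW}e^{tK}\,\Gamma'\,e^{tK^*}e^{tW^*}\,.
\end{equation}

To describe $K$ and $W$, we expand $u\in\Kc$ in the product basis:
\[
u(G,\G,\pi,F)=q^{-|F|}\sum_{S\subset E_0,\ \Ss\subset\mathsf E_0}u_{F,S,\Ss}(\pi)\,\chi_S(G)\chi_\Ss(\G)\,.
\]
Here $F$ is the set of sites carrying $\bc$, the set $S$ consists of the sites carrying $\ba$ or $\bd$, and $\Ss$ is the image under $\pi$ of the sites carrying $\bb$ or $\bd$. Thus $u_{F,S,\Ss}(\pi)=0$ unless $F\cap S=\emptyset$ and $\pi(F)\cap\Ss=\emptyset$. We have $\|u\|^2=\sum\|u_{F,S,\Ss}\|^2$. For $|F|=i$, the projection $\Pi_{i,j}$ acts on $u_{F,S,\Ss}$ as $P_{V(F),j}$. For $F\c\relax$-free notation we restrict to $F\cap S=\emptyset$, where
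\begin{align}
(Ku)_{F,S,\Ss}&=\sigma\,\one\{\pi(F)\cap\Ss=\emptyset\}\sum_{e\in F}u_{F-e,S,\Ss}\,,\label{eq:K}\\
(Wu)_{F,S,\Ss}&=\sigma^{-1}\sum_{e\in S}\sum_{\es\in\Ss}\one\{\pi(e)=\es\}\,u_{F+e,S-e,\Ss-\es}\,.\label{eq:W}
\end{align}

Let $\Kc_k$ consist of those $u$ in the image of $\Pi_{\le k}$ whose coefficients vanish unless $|S|,|\Ss|\le k$. The block projections preserve $\Kc_k$. We say that an operator has \emph{reach} $r$ if, for every $k$, it maps $\Kc_k$ into $\Kc_{k+r}$ and the image of $\Pi_{\le k}$ into that of $\Pi_{\le k+r}$.

Every single-site operator $z_e$ has reach $1$. Indeed, $(z_eu)_{F,S,\Ss}$ is a linear combination of terms $\one\{\pi(e)=\es\}u_{F',S',\Ss'}$, where $F',S'$ differ from $F,S$ at most in $e$, and $\Ss'$ differs from $\Ss$ at most in $\es$. The indicator depends on the images of two vertices, so the claim follows from Lemma~\ref{lem:levels}(a). Consequently $K,W,K^*,W^*$ have reach $1$, $\Gamma_r$ has reach $r$, and $\Gamma'_r$ has reach $r+1$.

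\subsection{Norm bounds for the factors}\label{subsec:norms}

We write $\bar K,\bar W,\bar\Gamma,\bar\Gamma'$ for the compressions of $K,W,\Gamma,\Gamma'$ to $\Kc_T$. The operators $K$ and $W$ have polynomially large norms in general. The weights were chosen so that conjugation by $\Omega$ controls both at once.

\begin{lemma}\label{lem:norms}
We have
\[
\|\Omega^{-1}\bar K\Omega\|,\ \|\Omega^{-1}\bar W\Omega\|\le CT^{3/2}\,,\qquad\|\bar\Gamma-I\|_\theta\le CT\theta\,,\qquad\|\bar\Gamma'\|_\theta\le C\sigma\sqrt{NT}\,.
\]
\end{lemma}

\begin{proof}
Let $u\in\Kc_T$ lie in the block $(i,j)$, so that $i\le T$ and $j\le2T$.

The indicator in \eqref{eq:K} commutes with the projections $P_{V(F),j'}$. By Lemma~\ref{lem:levels}(b), $Ku$ lies in the blocks $(i+1,j+\delta)$ with $\delta\in\{0,1,2\}$. By Cauchy--Schwarz,
\[
\|\Pi_{i+1,j+\delta}Ku\|^2\le\sigma^2(i+1)\sum_{F,S,\Ss}\ \sum_{v,v'\in V}\|P_{V(F)+v+v',\,j+\delta}\,u_{F,S,\Ss}\|^2\,.
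\]
We add $v$ and $v'$ one at a time and apply Lemma~\ref{lem:levels}(b) to each. A step that raises $j$ costs a factor $n$, and a step that does not costs a factor $2(j+1)$ at most. So the right side is at most $CT^3\sigma^2n^\delta\|u\|^2$.

For $W$, write $e=\{v,v'\}$ and split $\one\{\pi(e)=\es\}$ according to the images of $v$ and $v'$. Then \eqref{eq:W} has at most $2(T+1)^2$ terms, and Cauchy--Schwarz gives
\begin{multline*}
\|\Pi_{i-1,j-\delta}Wu\|^2\\
\le\frac{2(T+1)^2}{\sigma^2}\sum_{F,S,\Ss}\ \sum_{e=\{v,v'\}\in F}\ \sum_{\vs,\vs'}\big\|P_{V(F-e),\,j-\delta}\big(\one\{\pi(v)=\vs,\pi(v')=\vs'\}u_{F,S,\Ss}\big)\big\|^2\,.
\end{multline*}
The set $V(F-e)$ is obtained from $V(F)$ by deleting some of $v,v'$. We apply Lemma~\ref{lem:levels}(c) to each deletion. After one of the two vertices is deleted, the projections preserve the support condition on the other. It follows that the innermost sum vanishes unless $\delta\in\{0,1,2\}$, and is at most $Cn^{-\delta}\|u_{F,S,\Ss}\|^2$. So the right side is at most $CT^3\sigma^{-2}n^{-\delta}\|u\|^2$.

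In both cases, the norm from one block to another is at most $CT^{3/2}$ times the weight of the target divided by the weight of the source. For fixed $\delta$, distinct sources have distinct targets. Summing over the three values of $\delta$ proves the first two bounds.

Call a site \emph{active} in a product basis vector if it does not carry $\bo$. Vectors in $\Kc_T$ involve at most $3T$ active sites. Since $\gamma$ is self-adjoint and fixes $\bo$, the series $\Gamma$ preserves $\pi$ and the set of active sites, and acts as a tensor product over the active sites. On the span of vectors with at most $3T+1$ active sites we therefore have
\[
\|\Gamma-I\|_\theta\le(1+C\theta)^{3T+1}-1\le CT\theta\le1\,.
\]

Finally, write $\Gamma'=\Gamma\sum_ez_e$ with $z=\gamma^{-1}\gamma'$. By Lemma~\ref{lem:site}, $\|z\|_\theta\le C$. The $(\bo,\bo)$ entry of $z$ vanishes, and the row and column indexed by $\bo$ have $\theta$-norm at most $C\sigma$. We bound the three parts of $z$ separately, on vectors with at most $3T$ active sites. The part acting on $\bo^\perp$ contributes at most $CT$ to $\|\sum_ez_e\|_\theta$. The column indexed by $\bo$ activates one site. Each set of active sites then has at most $N$ successors and at most $3T+1$ predecessors, so by Cauchy--Schwarz this part contributes at most $C\sigma\sqrt{N(3T+1)}$. The row indexed by $\bo$ is the adjoint of an operator of the same kind and obeys the same bound. Since $T\le\sigma^2N$, the last claim follows.
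\end{proof}

\begin{proposition}\label{prop:operator}
Let $0\le r\le R$ and $Z\in\mathcal Z_r$. Then $Z$ and $Z^*$ have reach $r+1$, and their restrictions to $\Kc_{T-r-1}$ have norm at most $\theta^{-r}$. Moreover, $L_r^*$ has reach $r$ for every $r$.
\end{proposition}

\begin{proof}
Define series $\bar M$ and $\bar M'$ on $\Kc_T$ by \eqref{eq:product}, using $\bar K,\bar W,\bar\Gamma,\bar\Gamma'$. Define $\bar L,\bar Q,\bar Q'$ from them as in \eqref{eq:LQL}.

By \eqref{eq:product} and Lemma~\ref{lem:factor}, the operators $L_r,Q_r$ and their adjoints are linear combinations of products of block projections and of $K,W,K^*,W^*,\Gamma_b$, with total reach $r$. The same holds for $Q'_r$, with one factor $\Gamma'_b$ and total reach $r+1$. The barred operators are given by the same expressions in the barred factors. Starting from $\Kc_{T-r-1}$, no product leaves $\Kc_T$, so the barred and unbarred operators agree there. It thus suffices to prove
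\begin{equation}\label{eq:barred}
\|\bar Q-I\|_\theta\le1\,,\qquad\|\Omega^{-1}\bar L\Omega-I\|_\theta\le1\,,\qquad\|\bar Q'\|_\theta\le\Lambda\,.
\end{equation}

We use the following observation:
\begin{equation}\label{eq:damp}
\|\Omega^{-1}X\Omega\|\le\|X\|\ \text{ for lower triangular }X\,,\qquad\|\Omega Y\Omega^{-1}\|\le\|Y\|\ \text{ for upper triangular }Y\,.
\end{equation}
In both cases, the entry between two blocks of weights $\omega$ and $\omega'$ is multiplied by $\exp(-|\log\omega-\log\omega'|)$. This number equals $\E(\omega/\omega')^{\mathrm i\xi}$ for a standard Cauchy variable $\xi$. So the conjugated operator is an average of unitary conjugates of the original one, which proves \eqref{eq:damp}.

Let $\ell=\lceil3\log_2n\rceil$. By Lemma~\ref{lem:norms} and \eqref{eq:parameters},
\[
\big\|\Omega^{-1}e^{t\bar W}e^{t\bar K}\Omega-I\big\|_\theta\le\exp(C\theta T^{3/2})-1\le Cc_0\ell^{-3}\,.
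\]
For small $c_0$, Lemma~\ref{lem:factor} factors $\Omega^{-1}e^{t\bar W}e^{t\bar K}\Omega$ as $AA'$. Here $A$ is lower triangular with identity diagonal, $A'$ is upper triangular, and both are within $Cc_0\ell^{-2}$ of $I$ in $\|\cdot\|_\theta$. Put $H=\Omega A'\Omega^{-1}$. Then
\[
e^{t\bar W}e^{t\bar K}=(\Omega A\Omega^{-1})H\,,\qquad\|H-I\|_\theta\le Cc_0\ell^{-2}\,,
\]
where the bound comes from \eqref{eq:damp}. By Lemma~\ref{lem:norms} we also have $\|H\bar\Gamma H^*-I\|_\theta\le Cc_0\ell^{-2}$. A second application of Lemma~\ref{lem:factor} gives
\[
H\bar\Gamma H^*=\tilde L\tilde Q\tilde L^*\,,\qquad\|\tilde L-I\|_\theta,\ \|\tilde Q-I\|_\theta\le Cc_0\ell^{-1}\,,
\]
with $\tilde L$ lower triangular with identity diagonal, and $\tilde Q$ block diagonal. Hence
\[
\bar M=(\Omega A\Omega^{-1}\tilde L)\,\tilde Q\,(\Omega A\Omega^{-1}\tilde L)^*\,.
\]
This is a factorization of the form in Lemma~\ref{lem:factor}. By uniqueness,
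\[
\bar Q=\tilde Q\,,\qquad\Omega^{-1}\bar L\Omega=A\,(\Omega^{-1}\tilde L\Omega)\,,\qquad\bar Q'=(\tilde L^{-1}H)\,\bar\Gamma'\,(\tilde L^{-1}H)^*\,.
\]
Now \eqref{eq:barred} follows from \eqref{eq:damp} and Lemma~\ref{lem:norms}, provided $C_0$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:typical} via traces}\label{subsec:trace}

The last assertion of Proposition~\ref{prop:typical} is contained in Proposition~\ref{prop:operator}. For the norm bounds, we first choose a convenient basis in every fiber.

For each $F\subset E_0$ with $|F|\le2R$, choose an orthonormal basis of the image of $\sum_{j\le4R}P_{V(F),j}$ such that $\pi|_{V(F)}$ is constant on the support of each element. This is possible because the projection commutes with functions of $\pi|_{V(F)}$. For a basis element $g$, define $u^{F,g}\in\Kc$ by
\[
u^{F,g}(G,\G,\pi,F')=\one\{F'=F\}\,g(\pi)\qquad(F'\subset\Ec_\pi)\,.
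\]
In a given fiber, each $u^{F,g}$ is either zero or a unit vector, and the nonzero ones form an orthonormal basis of the image of $\Pi_{\le2R}$. The only nonzero coefficient of $u^{F,g}$ is $q^{|F|}g$, at the index $(F,\emptyset,\emptyset)$. So $u^{F,g}\in\Kc_{2R}$ and $\|u^{F,g}\|\le1$. There are at most $n^{4R}$ sets $F$, and each $g$ lies in $\Pc_{4R}$, which has dimension at most $n^{8R}$. Thus there are at most $n^{12R}$ pairs $(F,g)$.

Fix $r\le R$ and $Z\in\mathcal Z_r$, and let $h=\lceil7R(\log n)/(r+1)\rceil$. The operator $Y=\Pi_{\le2R}Z^*Z\Pi_{\le2R}$ is fiberwise and positive semidefinite. Since $2R+2h(r+1)\le T$, Proposition~\ref{prop:operator} applies to each of the $2h$ factors $Z$ and $Z^*$ in $Y^hu^{F,g}$. With norm and trace taken in the fiber, we get
\[
\E_\Ps\|Z\Pi_{\le2R}\|^{2h}\le\E_\Ps\operatorname{Tr}Y^h=\sum_{F,g}\langle u^{F,g},Y^hu^{F,g}\rangle_\Kc\le n^{12R}\theta^{-2hr}\,.
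\]
By Markov's inequality, $\|Z\Pi_{\le2R}\|$ exceeds $3^{r+1}\theta^{-r}$ with probability at most $n^{12R}3^{-2h(r+1)}\le n^{-2R}$. A union bound over the $3(R+1)$ choices of $r$ and $Z$ completes the proof.\qed

\section{Consequences for correlated graphs and quadratic assignment}\label{sec:consequences}

We use one simple fact. For a pseudo-density $\mu$ of level $D\ge2$, the numbers $\E_\pi[\mu\,\one\{\pi(e)=\es\}]$ are nonnegative, and so they form a doubly stochastic matrix indexed by $E_0\times\mathsf E_0$.

\begin{proof}[Proof of Corollary~\ref{cor:planted}]
Put $q'=q(1-\rho)$ and $q''=\rho q/(1-q')\le2\rho q$. Let $\pi^*$, two graphs $G',\G'\sim\mathbf G(n,q')$ on $V$ and $\Vs$, and a graph $J\sim\mathbf G(n,q'')$ on $V$ be independent. Set $G=G'\cup J$ and $\G=\G'\cup\pi^*(J)$. Since
\[
(1-q')(1-q'')=1-q\quad\text{and}\quad(1-q')^2(1-q'')=(1-q)^2+\rho\sigma^2\,,
\]
the triple $(\pi^*,G,\G)$ has law $\Qs_\rho$. By Markov's inequality, the number $|J|$ of edges of $J$ is at most $\rho_*qN\log n$ with high probability. By the fact above, passing from $(G',\G')$ to $(G,\G)$ raises the value of any level-$D$ pseudo-density by an amount in $[0,2|J|]$. The same is true of $|\Ec_\pi|$ for any $\pi$. Hence \eqref{eq:opt}, applied to $(G',\G')$, gives
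\[
\OPT\le Nq'^2+O(\rho_*qN\log n)\,.
\]

The assumption on $D$ implies $\rho_*\le(\log n)^{-20}$, $q'\ge1/n$ and $D\le n^{1/8}$. We apply \eqref{eq:main-1} to $(G',\G')$ with correlation $\rho_*(\log n)^3\le D^{-4}(\log n)^{-15}$. The error term satisfies
\[
n\sqrt{qD}(\log n)^2=O\big(\rho_*qN\sqrt{D\rho_*}\,(\log n)^2\big)=o(\rho_*qN)\,.
\]
So an optimal pseudo-density $\mu'$ for $(G',\G')$ has value at least $Nq'^2+\frac14\rho_*qN(\log n)^3$. This proves the first claim. The pseudo-density $\mu'$ is independent of $\pi^*$, and its value for $(G,\G)$ is at least $\SOS_D-2|J|$. This proves the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qap}]
For $q=n^{-1/2}$, \eqref{eq:opt} gives $\OPT=O(n\log n)$. Take $\rho=D^{-4}(\log n)^{-15}$ in \eqref{eq:main-1}. The error term is at most $n^{13/16}(\log n)^2$, so $\SOS_D\ge\frac14n^{3/2}D^{-4}(\log n)^{-15}$.
\end{proof}

\begin{remark}
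The lower bound carries over to the Gaussian Wigner model. Let $(w_e)_{e\in E_0}$ and $(w'_\es)_{\es\in\mathsf E_0}$ be independent standard normal variables. Let $2\le D\le n^{1/8}$ and $\rho=D^{-4}(\log n)^{-15}$. Apply \eqref{eq:main-1} with $q=1/2$ to the graphs of positive entries. The resulting $\mu$ depends only on the signs, and it gives $\sum_e\operatorname{sgn}(w_ew'_{\pi(e)})$ the value $(1+o(1))\rho N$. Conditionally on the signs, $\E_\pi[\mu\sum_ew_ew'_{\pi(e)}]$ is a bilinear form in the independent variables $|w_e|$ and $|w'_\es|$. The absolute values of its coefficients form a doubly stochastic matrix, so its variance is $O(N)$. Since $(\E|w_e|)^2>1/2$, this value exceeds $\rho N/2$ with high probability. The true maximum over $\pi$ is $O(n^{3/2}\sqrt{\log n})$.
\end{remark}

\appendix
\section{Complementary proofs}

\subsection{Proof of Lemma~\ref{lem:levels}}

We use three standard facts about the symmetric group $\Sigma$ on the $n'=n-|U|$ points of $V\setminus U$; see \cite{Sag01}. Let $d_\lambda$ and $\psi_\lambda$ be the dimension and character of the irreducible representation $\lambda$.
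\begin{itemize}
\item The projection onto the $\lambda$-isotypic component is $P_\lambda=\frac{d_\lambda}{n'!}\sum_{\tau\in\Sigma}\psi_\lambda(\tau)\tau$.
\item (Branching rule.) The restriction of $\lambda$ to the stabilizer of a point is the sum, without multiplicity, of the diagrams obtained from $\lambda$ by deleting one box.
\item (Hook formula.) $d_\lambda$ equals $n'!$ divided by the product of the hook lengths of $\lambda$.
\end{itemize}
If the first two rows satisfy $\lambda_1>\lambda_2$, let $\lambda^-$ be $\lambda$ with the last box of its first row deleted. This deletion lowers by one each remaining hook length of the first row and changes no other. Those hook lengths include $2,\dots,\lambda_1-\lambda_2$, and $\prod_{h=2}^kh/(h-1)=k$. Hence
\begin{equation}\label{eq:hook}
n'\,d_{\lambda^-}/d_\lambda\ge\lambda_1-\lambda_2\,.
\end{equation}

(a) We may assume $|U|\le J\le n$. A function depends only on $\pi|_{U'}$ exactly when it is invariant under the permutations of $V\setminus U'$. Decompose $L^2(\B)$ into irreducible representations of $\Sigma$. In a summand of type $\lambda$, the span of such invariant vectors, over all $U'\supset U$ with $|U'|=J$, is a subrepresentation. By the branching rule it is nonzero exactly when $\lambda_1\ge n-J$, and then it is the whole summand.

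(b) For $v\in U$ the decomposition is trivial, and for $v\notin U$ it follows from the branching rule. The operator $\sum_{v\notin U}P_{U+v,j+1}$ is the action of a central element of the group algebra of $\Sigma$. In a representation $\lambda$ with $\lambda_1=n-j$, its trace is $n'd_{\lambda^-}$. So it acts there as the scalar $n'd_{\lambda^-}/d_\lambda$. This scalar is at least $n-2j$, by \eqref{eq:hook} and $\lambda_2\le j$. Both bounds now follow from
\[
\sum_{v\in V}\big(\|P_{U+v,j}g\|^2+\|P_{U+v,j+1}g\|^2\big)=n\|g\|^2\,.
\]

(c) The decomposition follows from the branching rule. Split $g$ into isotypic components $g_\nu$ under the stabilizer $\Sigma_v$ of $v$ in $\Sigma$. Each is still supported on $\{\pi(v)=\vs\}$, and $\nu_1=n-j$. We have $P_{U,j-1}g_\nu=P_\lambda g_\nu$, where $\lambda^-=\nu$, and these vectors are orthogonal for distinct $\nu$. If $\tau\notin\Sigma_v$, then $g_\nu$ and $\tau g_\nu$ have disjoint supports. Therefore
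\[
\|P_\lambda g_\nu\|^2=\frac{d_\lambda}{n'!}\sum_{\tau\in\Sigma_v}\psi_\lambda(\tau)\langle g_\nu,\tau g_\nu\rangle=\frac{d_\lambda}{n'd_\nu}\|g_\nu\|^2\,,
\]
where the last step uses the branching rule and the projection formula for $\Sigma_v$. By \eqref{eq:hook}, the last factor $d_\lambda/(n'd_\nu)$ is at most $1/(n-2j)\le2/n$.\qed

\subsection{Proof of Lemma~\ref{lem:factor}}

The factorization is equivalent to
\[
X+\Delta+Y=Z-I-(X\Delta+XY+\Delta Y+X\Delta Y)\,.
\]
The coefficient of $t^r$ on the right involves only coefficients of $X,\Delta,Y$ of lower index. Its strictly lower, diagonal and strictly upper parts must be $X_r,\Delta_r,Y_r$. This proves existence, uniqueness and the stated form of the coefficients. Uniqueness gives $Y=X^*$ when $Z=Z^*$.

Taking the block diagonal part of an operator does not increase its norm. Taking a strictly triangular part increases the norm by a factor at most $\ell$. To see this, split the blocks dyadically. The triangular part is then a sum of $\ell$ operators, each a direct sum of submatrices with disjoint rows and columns.

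Let $x_r$ be the largest $\theta$-norm among $X,\Delta,Y$ after truncation at order $r$. Then $x_0=0$ and
\[
x_r\le\ell\big(\varepsilon+3x_{r-1}^2+x_{r-1}^3\big)\,.
\]
If $x_{r-1}\le2\ell\varepsilon\le1$, the right side is at most $\ell\varepsilon(1+16\ell^2\varepsilon)\le2\ell\varepsilon$. The bound follows by induction.\qed

\subsection{Proof of Lemma~\ref{lem:site}}

Put $\kappa=(1-2q)/\sigma$, the third moment of $\chi(G_e)$, and write $[g,g']=\langle g,mg'\rangle$. We have $q\chi(1)=\sigma$ and $\sigma\chi(1)=1-q$. From \eqref{eq:m}, the form $[\cdot,\cdot]$ has the following matrix in the basis $\bo,\ba,\bb,\bc,\bd$:
\[
\begin{pmatrix}
1&0&0&t\sigma&t^2\\
0&1&t^2&t(1-q)&t^2\kappa\\
0&t^2&1&t(1-q)&t^2\kappa\\
t\sigma&t(1-q)&t(1-q)&1&t(1-q)^2/\sigma\\
t^2&t^2\kappa&t^2\kappa&t(1-q)^2/\sigma&1+t^2\kappa^2
\end{pmatrix}.
\]
The operator $(\mathsf x^*)^{-1}=(I-t\mathsf w^*)(I-t\mathsf k^*)$ fixes $\bo,\ba,\bb$. It sends $\bc$ to $\bc'=\bc-t\sigma\bo$ and $\bd$ to $\bd'=\bd-t\sigma^{-1}\bc$. So $\gamma=\mathsf x^{-1}m(\mathsf x^*)^{-1}$ is the matrix of $[\cdot,\cdot]$ on the vectors $\bo,\ba,\bb,\bc',\bd'$. With $\beta=q/\sigma\le1$, it equals
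\[
\gamma=\begin{pmatrix}
1&0&0&0&0\\
0&1&t^2&t(1-q)&-t^2\beta\\
0&t^2&1&t(1-q)&-t^2\beta\\
0&t(1-q)&t(1-q)&1-t^2\sigma^2&-t(2-q)\beta\\
0&-t^2\beta&-t^2\beta&-t(2-q)\beta&1+2t^2\beta^2
\end{pmatrix}.
\]
This has the stated properties.

Next, \eqref{eq:m} gives $[g,\iota g']=\xi(g)\xi(g')+\zeta(g)\zeta(g')$, where $\xi(g)=qg(11)$ and $\zeta(g)=t\sigma g(11)+qg(*)$. On $\bo,\ba,\bb,\bc',\bd'$ these functionals take the values
\begin{align*}
\xi&=\big(q,\ \sigma,\ \sigma,\ -tq\sigma,\ 1-q\big)\,,\\
\zeta&=\big(t\sigma,\ t(1-q),\ t(1-q),\ 1-t^2\sigma^2,\ -t(2-q)\beta\big)\,.
\end{align*}
Hence $\gamma'=\xi^{\mathsf T}\xi+\zeta^{\mathsf T}\zeta-(q^2+t^2\sigma^2)\gamma$. All its coefficients are bounded, and its $(\bo,\bo)$ entry is zero. Since $q\le\sigma$, the other entries of its first column have coefficients $O(\sigma)$.\qed

\end{document}
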